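# The space-time law of polynuclear growth and the Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matetski, Quastel and Remenik expressed the equal-time distributions of polynuclear growth (PNG), for arbitrary initial data, as Fredholm determinants governed by the non-Abelian 2D Toda lattice. We remove the equal-time restriction. The joint law at any finite set of space-time points is a contour integral of one explicit Fredholm determinant. This determinant is governed by the non-Abelian Toda lattice, and it also solves the scalar 2D Toda equation in each point separately. For space-like points the integral disappears, so the multipoint distribution function itself solves a closed scalar system. We prove that this system, with elementary boundary conditions, has no other solution.

## 1. Introduction

### 1.1 The model

Let $h_0:\mathbb R\to\mathbb Z\cup\{-\infty\}$ be upper semicontinuous. We use light-cone coordinates
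$$p=(u,v)=(t+x,\;t-x),$$
and write $q\le p$ for the coordinatewise order. The nucleations form a Poisson process of intensity $du\,dv=2\,dt\,dx$. Let $\lambda(q,p)$ be the largest number of nucleations on an increasing chain from $q$ to $p$. For $t>0$, the PNG height and its deterministic lower bound are
$$h(p)=\max_{-v\le y\le u}\{h_0(y)+\lambda((y,-y),p)\},\qquad \underline h(p)=\max_{-v\le y\le u}h_0(y);$$
see [MQR, §2.1]. For $\mathbf p=(p_1,\dots,p_n)$ and $r\in\mathbb Z^n$ we study
$$F_r(\mathbf p)=\mathbb P\big(h(p_i)\le r_i,\ i=1,\dots,n\big).$$

Call $(\mathbf p,r)$ *allowed* if $r_i\ge\underline h(p_i)$ for all $i$. If $(\mathbf p,r)$ is not allowed, then $F_r(\mathbf p)=0$. If it is, then $F_r(\mathbf p)\ge\exp(-2\sum t_i^2)$, by considering the event that the backward light cones contain no nucleation.

### 1.2 Previous results

Matetski, Quastel and Remenik [MQR] treat all $h_0$ when $t_1=\dots=t_n$. They prove that $F_r$ is a Fredholm determinant on the allowed set, and that $F_{r+\mathbf 1}/F_r=\det Q_r$ for a solution $Q_r$ of the non-Abelian 2D Toda equation. They obtain a scalar equation for $n=1$. They conjecture that their determinant vanishes off the allowed set (§4.5), and they leave the well-posedness of the Toda equation open (§2.2.3).

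The closest other results are the following.

* PNG along space-like paths was solved for droplet data in [BO] and for flat data in [BFS].
* Multi-time formulas are known for discrete droplet PNG [JR], periodic TASEP [BL] and TASEP [L]. Liao and Liu [LL] treat the KPZ fixed point with compactly supported data, and [BLL] treats the periodic fixed point with general data.
* Baik, Prokhorov and Silva [BPS] found integrable PDEs for the multi-time determinants of the two fixed points with narrow wedge data.
* Rodriguez [R] derives closed matrix equations for many other KPZ models. His scalar equation for the multipoint law of the KPZ fixed point has a forcing term built from the matrix unknown.
* Quastel and Rodriguez [QR] prove that the KP equation characterizes the one-point laws of the KPZ fixed point.
* Chen and Zhang [CZ] give an equal-time Pfaffian formula for half-space PNG with locally piecewise constant data. They also prove the half-space analogue of the vanishing conjecture.

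To my knowledge, three things were not known for continuous PNG: the full space-time law for general data together with its Toda equations, a closed scalar equation for the multipoint laws with general data, and a uniqueness theorem for these equations. We prove all three.

### 1.3 Results

On $\ell^2(\mathbb Z)$ let $S|y\rangle=|y-1\rangle$ and $\Delta=S+S^{-1}-2$. Let $\chi_s$ be the projection onto $\{y>s\}$. Put
$$U(u,v)=e^{uS-vS^{-1}},\qquad P(u,v,s)=U(u,v)\,\chi_s\,U(u,v)^{-1}.$$

Consider the random walk with generator $\Delta$, started from $y$ at time $a$. For $a\le b$, let $H_{a,b}(y,y')$ be the probability that it is $\le h_0(c)$ at some time $c\in[a,b]$ and is at $y'$ at time $b$. Set $H_{a,b}=0$ for $a>b$. Define
$$J_{a,b}=e^{a\Delta}H_{a,b}e^{-b\Delta},\qquad N_{a,b}=1-J_{a,b}.$$
The operator $J_{a,b}$ is the scattering transform of [MQR].

Let $p_1,\dots,p_n$ be distinct points with $t_i>0$.

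* Write $k\prec i$ if $p_k\le p_i$ and $k\ne i$. Call $k$ *maximal* if there is no such $i$.
* Write $i\rhd j$ if $u_i>u_j$ and $v_i<v_j$. Such a pair is called *space-like*.

For complex $z_1,\dots,z_n$, with $z_k\neq0$ unless $k$ is maximal, set
$$\rho_i=(1-z_i)\prod_{k\prec i}z_k^{-1},\qquad 
\gamma_{ij}=z_i\delta_{ij}-\mathbf 1_{i\rhd j}\,\rho_i\!\!\prod_{k\prec i,\;k\prec j}\!\!z_k,\qquad A_{ij}=\rho_i+\gamma_{ij}.$$
Write $P_i=P(u_i,v_i,r_i)$ and $N_{ij}=N_{-v_i,u_j}$. Define block operators on $\ell^2(\mathbb Z)^n$ by
$$G_{ij}=\rho_iN_{ij}+\gamma_{ij},\qquad X_{ij}=\delta_{ij}(1-P_i)+P_iG_{ij}P_j.\tag{1}$$
Let $\sigma(A)=A\otimes\chi_0+I\otimes(1-\chi_0)$. We show in Section 2 that $\det A=1$ and that $X-\sigma(A)$ is trace class. Hence the Fredholm determinant
$$D_r(z)=\det\big(\sigma(A)^{-1}X\big)$$
is well defined and holomorphic in $z$.

**Theorem 1 (space-time law).** *For every upper semicontinuous $h_0$, all distinct points $p_1,\dots,p_n$ with $t_i>0$, and all $r\in\mathbb Z^n$,*
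$$F_r(\mathbf p)=\oint\!\cdots\!\oint D_r(z)\prod_{i=1}^n\frac{dz_i}{2\pi\mathrm i\,z_i(1-z_i)}.\tag{2}$$
*The contours are positively oriented circles about $0$ of radius less than $1$.*

If $i$ is maximal, the $z_i$ integral simply sets $z_i=0$. For example, for two points with $1\prec2$ there is a single integral, over $z=z_1$, and
$$G=\begin{pmatrix}z+(1-z)N_{11}&(1-z)N_{12}\\ z^{-1}N_{21}&z^{-1}N_{22}\end{pmatrix}.$$

Let $\mathbf U=\operatorname{diag}(U(p_i))$, $W=\mathbf U^{-1}G\mathbf U$ and $\chi_r=\operatorname{diag}(\chi_{r_i})$. When $D_r\ne0$, let $R_r$ be the inverse of $\chi_rW\chi_r$ on $\operatorname{Ran}\chi_r$, extended by zero. Define the $n\times n$ matrix
$$(Q_r)_{ij}=\langle r_i+1|(R_r)_{ij}|r_j+1\rangle .$$
Let $e_i$ be the $i$-th unit vector and $\mathbf 1=\sum e_i$.

**Theorem 2 (Toda equations).** *In the setting of Theorem 1, fix $z$.*

*(a) Fix $i$ with $r_i>\underline h(p_i)$, and suppose that $u_i\ne u_j$ and $v_i\ne v_j$ for all $j\neq i$. If $D_r\ne0$, then*
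$$\partial_{v_i}\partial_{u_i}\log D_r=\frac{D_{r+e_i}D_{r-e_i}}{D_r^2}-1.$$

*(b) Suppose that $r_i>\underline h(p_i)$ for all $i$, and that $D_{r-\mathbf 1}D_rD_{r+\mathbf 1}\ne0$. Then $\det Q_r=D_{r+\mathbf 1}/D_r$. With $\partial_u=\sum_i\partial_{u_i}$ and $\partial_v=\sum_i\partial_{v_i}$,*
$$\partial_v\big(\partial_uQ_r\,Q_r^{-1}\big)+Q_rQ_{r-\mathbf 1}^{-1}-Q_{r+\mathbf 1}Q_r^{-1}=0.$$

By (2), $D_r$ is not identically zero when $(\mathbf p,r)$ is allowed. So the nonvanishing hypothesis in (b) holds for generic $z$.

**Corollary 3 (space-like points).** *If the points are pairwise space-like, then $F_r=D_r(0)$ for all $r\in\mathbb Z^n$. Theorem 2(b) then holds with $F$ in place of $D$. For allowed $(\mathbf p,r)$ and each $i$ with $r_i>\underline h(p_i)$,*
$$\partial_{v_i}\partial_{u_i}\log F_r=\frac{F_{r+e_i}F_{r-e_i}}{F_r^2}-1.\tag{3}$$
*At equal times, $D_r(0)$ is the determinant of [MQR]. That determinant therefore vanishes off the allowed set, as conjectured there.*

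The space-like hypothesis in (3) cannot be dropped. Take $h_0\equiv0$, $u_1<u_2$, $v_1<v_2$ and $r_1=r_2\ge1$. Then $F_r=F_{r+e_1}$ is locally independent of $p_1$, while $F_{r-e_1}<F_r$. This is why Theorem 2 concerns the integrand.

For the last theorem, let $\mathcal S_n$ be the set of $\mathbf p\in(\mathbb R^2)^n$ with $u_1\le\dots\le u_n$ and $v_1\ge\dots\ge v_n$. We put $h(p)=\underline h(p)=-\infty$ when $t\le0$, so that such points impose no constraint.

**Theorem 4 (the scalar equations determine the law).** *The functions $F_r(\mathbf p)$ on $\mathcal S_n\times\mathbb Z^n$, $n\ge0$, form the unique family of Borel functions with the following properties.*

1. *$F=0$ off the allowed set. On the allowed set $F>0$, and $\log F$ is bounded for bounded $\mathbf p$, uniformly in $r$.*
2. *$F=1$ for $n=0$. A point with $t\le0$ may be deleted. Two coincident points may be merged into one carrying the smaller of their two levels.*
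3. *Equation (3) holds in the following integrated form. Fix $i$, $r$ and the points other than $p_i$, and regard $F$ as a function of $p_i$. Suppose that $\mathbf p\in\mathcal S_n$ and $(\mathbf p,r)$ is allowed for all $p_i$ in $\mathcal R=[u,u']\times[v,v']$. Then*
$$\log\frac{F_r(u',v')F_r(u,v)}{F_r(u,v')F_r(u',v)}=\iint_{\mathcal R}\Big(\frac{F_{r+e_i}F_{r-e_i}}{F_r^2}-1\Big)du_i\,dv_i.\tag{4}$$

The initial data enter this problem only through the allowed set. Theorem 4 answers the well-posedness question of [MQR], in integrated form, for all $n$. We do not take KPZ scaling limits in this paper.

**Method and credit.** We sweep the plane in the $u$ direction, as for Hammersley's process [AD], and show that the right side of (2) is a martingale. The observation that a nucleation is a rank-one perturbation, so that a linear identity for the kernel passes to the determinant, is from [MQR]. Auxiliary contour integrals like those in (2) appear in [BL, JR, L]. The derivation of Toda equations by Gaussian elimination is classical [UT]. The main new ingredient is the choice of $\rho$ and $\gamma$. With this choice the integral vanishes once a constraint is violated (Lemma 8), and it discards a constraint once it is met (Lemma 10).

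## 2. Preliminaries

### 2.1 The idempotents

Direct computation gives, for $P=P(u,v,s)$ and $U=U(u,v)$,
$$\partial_uP=[S,P]=U|s\rangle\langle s+1|U^{-1},\qquad \partial_vP=U|s+1\rangle\langle s|U^{-1}.\tag{5}$$
Integrating from $u=v=0$ shows that $P-\chi_s$ is trace class and has trace zero. Since $e^{\pm vS^{-1}}$ preserves $\operatorname{Ran}\chi_s$,
$$\operatorname{Ran}P(u,v,s)=e^{uS}\operatorname{Ran}\chi_s,\qquad P(u,v,s)P(u,v',s')=P(u,v',s')\quad\text{if } s\le s'.\tag{6}$$

### 2.2 The determinant

For any invertible matrix $A$ and any $X$ with $X-\sigma(A)$ trace class, put $\operatorname{Det}X=\det(\sigma(A)^{-1}X)$. Since $\sigma$ is multiplicative, standard properties of Fredholm determinants [S] give the following.

* $\operatorname{Det}$ is multiplicative, and it is nonzero exactly when $X$ is invertible.
* For block triangular $X$, $\operatorname{Det}X$ is the product over the diagonal blocks.
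* If $X,X'$ have the same $A$ and $X$ is invertible, then $\operatorname{Det}X'/\operatorname{Det}X=\det(X^{-1}X')$.

For fixed $A$, $\operatorname{Det}$ is Fréchet differentiable in trace norm. If $\Gamma$ has rank at most one, then $\theta\mapsto\operatorname{Det}(X+\theta\Gamma)$ is affine. Hence
$$\operatorname{Det}(X+\Gamma)-\operatorname{Det}X=\operatorname{Det}'(X)[\Gamma].\tag{7}$$

### 2.3 The coefficients

Relabelling the points does not change $D_r$. Here and in Section 3, we take $p_1$ to be the lexicographically smallest point. Then $u_1\le u_j$ for all $j$, and no $k$ satisfies $k\prec1$. For $i\ge2$ we have $1\prec i$ if $v_i\ge v_1$, and $i\rhd1$ otherwise.

Let primes denote objects built from $p_2,\dots,p_n$ alone. For $i,j\ge2$,
$$\begin{gathered}\rho_1=1-z_1,\qquad\gamma_{11}=z_1,\qquad\gamma_{1j}=0,\qquad\gamma_{i1}=-\rho_i\mathbf 1_{i\rhd1},\\ \rho_i=z_1^{-\mathbf 1_{1\prec i}}\rho_i',\qquad\gamma_{ij}=\gamma'_{ij}.\end{gathered}\tag{8}$$
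The last identity holds because $1\prec i$ and $i\rhd j$ together imply $1\prec j$, so the two powers of $z_1$ cancel.

Thus $A_{11}=1$, $A_{1j}=1-z_1$ and $A_{i1}=\rho_i\mathbf 1_{1\prec i}$. It follows that $A_{ij}-A_{i1}A_{1j}=A'_{ij}$. By induction, $\det A=1$.

### 2.4 The hit operators

Suppose $h_0\le\bar s$ on $[a,b]$. The number $\xi$ of jumps of the walk in $[a,b]$ is Poisson with mean $2(b-a)$. Reversing the walk gives
$$\|H_{a,b}\chi_s\|_1\le\sum_{y'>s}\sum_yH_{a,b}(y,y')\le\sum_{y'>s}\mathbb P(\xi\ge y'-\bar s)=\mathbb E(\xi+\bar s-s)_+.\tag{9}$$
We also have
$$J_{a,b}U(u,v)\chi_s=e^{2b}e^{a\Delta}\,\big(H_{a,b}e^{(u-b)S}\chi_s\big)\,e^{-(v+b)S^{-1}}\chi_s.\tag{10}$$

Take $b=u=u_j$ in (10). By (9), $(1-N_{ij})P_j$ is trace class. Together with §2.1, this shows that $X-\sigma(A)$ is trace class.

We say that $h_0$ has *finite support* if it equals $-\infty$ outside a finite set. In that case the Markov property of the walk gives
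$$N_{a,b}=\prod_{y\in[a,b]:\ h_0(y)>-\infty}P(y,-y,h_0(y)),\tag{11}$$
with $y$ increasing from left to right.

**Lemma 5.** *There are finitely supported $h_0^{(k)}\le h_0$ with two properties. For each $p$ with $t>0$, almost surely $h^{(k)}(p)=h(p)$ for large $k$. For the given points, $\|X^{(k)}-X\|_1\to0$, locally uniformly in $z$.*

*Proof.* Choose a countable set $\mathcal Y$ containing:

* all $u_i$ and $-v_i$;
* a dense subset of each closed set $\{h_0\ge s\}$;
* the finite endpoints of the complementary intervals of each of these sets.

If $a<b$ and $\{h_0\ge s\}$ meets $[a,b]$, then it meets $[a,b]\cap\mathcal Y$. Let $h_0^{(k)}$ equal $h_0$ on the first $k$ points of $\mathcal Y$ and $-\infty$ elsewhere.

The starting points $y$ compatible with a given chain of nucleations ending at $p$ form a nondegenerate closed interval. So an optimal $y$ can be taken in $\mathcal Y$. This gives the first claim.

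Almost surely the walk does not jump at a time in $\mathcal Y$. Apply the property of $\mathcal Y$ to the closures of its intervals of constancy. This shows that if the walk is $\le h_0$ somewhere in $[-v_i,u_j]$, then it is so at a point of $\mathcal Y$ in that interval. Hence $H^{(k)}_{-v_i,u_j}\uparrow H_{-v_i,u_j}$ entrywise. The second claim follows from (9), (10) and dominated convergence. ∎

**Lemma 6.** *If $h_0(b)<s$, then as $b'\to b$,*
$$\|(N_{a,b'}-N_{a,b})U(b',v)\chi_s\|_1=O(|b'-b|^2).$$
*If $h_0(a)<s$, then as $a'\to a$,*
$$\|\chi_sU(u,-a')^{-1}(N_{a',b}-N_{a,b})\|_1=O(|a'-a|^2).$$

*Proof.* Let $b_-<b_+$ be $b,b'$ in increasing order. Put $\varepsilon=b_+-b_-$ and $c=\max(a,b_-)$. By the Markov property,
$$N_{a,b_-}-N_{a,b_+}=N_{a,b_-}J_{c,b_+}.$$
For small $\varepsilon$, upper semicontinuity gives $h_0\le s-1$ on $[b_-,b_+]$.

Apply (10) and expand $e^{(b'-b_+)S}$. Use $S^k\chi_s=\chi_{s-k}S^k$ and then (9), where now $\mathbb E\xi\le2\varepsilon$. The first norm is at most a constant times
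$$\sum_{k\ge0}\frac{\varepsilon^k}{k!}\,\mathbb E(\xi+k-1)_+=O(\varepsilon^2).$$
The second estimate is the transpose of the first, applied to the reflected data $h_0(-\,\cdot)$. ∎

## 3. Proof of Theorem 1

### 3.1 Fronts

A *seed* is a triple $(\alpha,\beta,s)\in\mathbb R^2\times\mathbb Z$. It represents a narrow wedge of level $s$ placed at $(\alpha,\beta)$. A *front* $\omega$ is a finite list of seeds along which $\alpha$ is nondecreasing and $\beta$ is nonincreasing. With nucleations in the whole plane, put
$$h_\omega(p)=\max\{s+\lambda((\alpha,\beta),p):(\alpha,\beta,s)\in\omega,\ (\alpha,\beta)\le p\},$$
where $\max\emptyset=-\infty$.

A front is *admissible* if there is no seed and no $i$ with both $\alpha>u_i$ and $\beta>v_i$. It *violates* $p_m$ if it has a seed with $(\alpha,\beta)\le p_m$ and $s>r_m$.

Let $N_{ij}(\omega)$ be the product, in list order, of the $P(\alpha,\beta,s)$ over the seeds with $\beta\le v_i$ and $\alpha\le u_j$. Define $X(\omega)$ by (1). Let $\Phi(\omega)$ be the right side of (2) with $\operatorname{Det}X(\omega)$ in place of $D_r$.

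**Proposition 7.** *For every admissible front, $\mathbb P(h_\omega(p_i)\le r_i\ \forall i)=\Phi(\omega)$.*

If $h_0$ has finite support, the seeds $(y,-y,h_0(y))$ form an admissible front. By (11), the proposition gives Theorem 1 for such $h_0$. Lemma 5 then gives it in general. It remains to prove the proposition.

### 3.2 Violated constraints

**Lemma 8.** *If an admissible front violates some $p_m$, then $\Phi(\omega)=0$.*

*Proof.* We first reduce to finite dimensions. Let $\Pi_L$ be the projection onto the box $[-L,L]$. For each idempotent $P=P(u,v,s)$ occurring in $X(\omega)$, the operators $\chi_s+\Pi_L(P-\chi_s)\Pi_L$ converge to $P$ in trace norm.

For large $L$, let $P^L$ be the Riesz idempotent of this operator for the circle of radius $1/2$ about $1$. Then $P^L$ commutes with $\Pi_L$, equals $\chi_s$ off the box, and converges to $P$ in trace norm. The integer $\operatorname{Tr}(P^L-\chi_s)$ tends to $0$. So for large $L$ the rank of $P^L$ on the box is $L-s$.

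Replace every $P$ by $P^L$. The determinants converge uniformly on the contours, so it suffices to show that the $z_m$ integral vanishes after this replacement. We drop the superscript $L$.

Off the box, $X$ now equals $\sigma(A)$. Since $\det A=1$,
$$\operatorname{Det}X=\prod_i\rho_i^{d_i}\cdot\det\big[P_i(N_{ij}+C_{ij})P_j\big].\tag{12}$$
The last matrix acts on the direct sum of the ranges of the $P_i$ in the box. These have dimensions $d_i=L-r_i$, and
$$C_{ij}=\frac{\gamma_{ij}}{\rho_i}=\delta_{ij}\frac{z_i}{1-z_i}\prod_{k\prec i}z_k-\mathbf 1_{i\rhd j}\prod_{k\prec i,\;k\prec j}z_k .$$
In particular, the matrix in (12) is holomorphic in $|z_m|<1$.

Let $(\alpha,\beta,s)$ be a seed violating $p_m$, with idempotent $P_*$. Define
$$\mathcal K=\{i:p_i\ge p_m\},\qquad\mathcal I=\{i:v_i\ge v_m\text{ or }u_i<\alpha\},\qquad\mathcal J=\mathcal K\cup\mathcal I^c .$$
Then $\mathcal I\cap\mathcal J=\mathcal K$, and $\mathcal I\cup\mathcal J$ contains every index. Let $i\in\mathcal I$ and $j\in\mathcal J$. We make two observations.

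First, $v_i\ge\beta$, using admissibility when $u_i<\alpha$. Also $u_j\ge\alpha$. So $N_{ij}$ contains the factor $P_*$. The factors to its left are selected by $i$ alone, and those to its right by $j$ alone. Hence the whole $\mathcal I\times\mathcal J$ block of $[P_iN_{ij}P_j]$ factors through $P_*$ and has rank at most $L-s$.

Second, $C_{ij}$ vanishes at $z_m=0$. This is clear if $i=j$, since then $i\in\mathcal K$. Suppose $i\rhd j$. Then $u_i>u_j\ge\alpha$, so $v_i\ge v_m$. Therefore $v_j>v_m$, so $j\in\mathcal K$ and $u_i>u_j\ge u_m$. Thus $m\prec i$ and $m\prec j$, as required.

At $z_m=0$, the matrix in (12) therefore has rank at most $L-s+\sum_{i\notin\mathcal K}d_i$. Its determinant vanishes to order at least the corank, which is at least
$$\sum_{i\in\mathcal K}d_i-(L-s)=s-r_m+\sum_{i:\,m\prec i}d_i .$$
The prefactor in (12) has a pole of order $\sum_{i:\,m\prec i}d_i$. Since $s>r_m$, $\operatorname{Det}X$ is holomorphic in $|z_m|<1$ and vanishes at $0$. So the $z_m$ integral is zero. ∎

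### 3.3 The generator identity

For $\tau\le u_1$, a *$\tau$-front* is an admissible front all of whose seeds have $\alpha\ge\tau$. The seeds with $\alpha=\tau$ are called *active*. We use the following notation.

* $g(v)$ is the largest level of an active seed with $\beta\le v$, or $-\infty$ if there is none.
* $M(v,w)$ is the product, in list order, of the idempotents of the active seeds with $w<\beta\le v$. We put $M(v)=M(v,-\infty)$.
* $\omega\oplus w$ is the $\tau$-front obtained by inserting the seed $(\tau,w,g(w)+1)$. If $g(w)=-\infty$, it is $\omega$. We ignore the finitely many $w$ that equal some $\beta$.
* $\partial_\tau$ is the derivative obtained by moving the first coordinate of all active seeds together.
* $V=\max_iv_i$.

By (6) and induction on the number of factors,
$$\operatorname{Ran}M(v)\subset e^{\tau S}\operatorname{Ran}\chi_{g(v)}=U(\tau,v)\operatorname{Ran}\chi_{g(v)}.\tag{13}$$

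**Lemma 9.** *For every $\tau$-front with $\tau<u_1$,*
$$\partial_\tau\Phi(\omega)+\int_{-\infty}^V\big(\Phi(\omega\oplus w)-\Phi(\omega)\big)\,dw=0.$$

*Proof.* If $\omega$ violates a point, then so do all the fronts involved, and Lemma 8 applies. So assume that there is no violation. Then $g(v_i)\le r_i$ for all $i$.

Write $U_w=U(\tau,w)$. With $g=g(w)$, define
$$\Theta(w)=U_w|g+1\rangle\langle g+1|U_w^{-1}M(w),\qquad\Xi(w)=U_w|g\rangle\langle g+1|U_w^{-1}M(w).$$
Both are taken to be $0$ if $g=-\infty$. By (13), an insertion at $w\le v$ changes $M(v)$ by $-M(v,w)\Theta(w)$. By (5), $\partial_\tau M(v)=[S,M(v)]$. We claim that
$$[S,M(v)]-\int_{-\infty}^vM(v,w)\Theta(w)\,dw=\Xi(v).\tag{14}$$

Both sides vanish for very negative $v$. Between seeds, the left side has $v$-derivative $-\Theta(v)$. So does the right side, because
$$\partial_vU_v|g\rangle=-U_v|g+1\rangle,\qquad\partial_v\langle g+1|U_v^{-1}M=\langle g|U_v^{-1}M=0,$$
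where the last equality is (13).

Now let $v$ pass an active seed of level $s$, with idempotent $P$. Seeds with equal $\beta$ are treated one at a time. The product $M$ becomes $PM$. If (14) held before, its left side becomes
$$[S,P]M+P\,\Xi=U_v|s\rangle\langle s+1|U_v^{-1}M+P\,\Xi .$$
If $s<g$, the first term vanishes by (13), and $P\Xi=\Xi$. If $s\ge g$, then $P\Xi=0$. In both cases the result is $U_v|g'\rangle\langle g'+1|U_v^{-1}PM$ with $g'=\max(g,s)$. This is the new value of $\Xi$, so (14) is proved.

Since $S$ lowers levels and $g(v_i)\le r_i$, we have $\chi_{r_i}e^{(\tau-u_i)S}|g(v_i)\rangle=0$. Hence
$$P_i\,\Xi(v_i)=0.\tag{15}$$

Let $Z_j$ be the ordered product over the inactive seeds with $\alpha\le u_j$. If $g(v_i)>-\infty$, every inactive seed has $\beta\le v_i$, so $N_{ij}=M(v_i)Z_j$. If $g(v_i)=-\infty$, row $i$ is affected neither by $\partial_\tau$ nor by insertions. In both cases,
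$$\partial_\tau X_{ij}=\rho_iP_i[S,M(v_i)]Z_jP_j,$$
$$X_{ij}(\omega\oplus w)-X_{ij}(\omega)=-\mathbf 1_{w\le v_i}\,\rho_iP_iM(v_i,w)\,\Theta(w)\,Z_jP_j .$$
By (14) and (15),
$$\partial_\tau X+\int_{-\infty}^V\big(X(\omega\oplus w)-X(\omega)\big)\,dw=0 .$$

The whole block operator $X(\omega\oplus w)-X(\omega)$ factors through $\Theta(w)$, so it has rank at most one. Apply $\operatorname{Det}'(X)$ to the last identity, use (7), and integrate over $z$. ∎

### 3.4 Removing a point

**Lemma 10.** *If a $u_1$-front $\omega$ does not violate $p_1$, then $\Phi(\omega)=\Phi'(\omega)$. Here $\Phi'$ is built from $p_2,\dots,p_n$, and equals $1$ if $n=1$.*

*Proof.* Suppose $v_i\le v_1$. The seeds in $N_{i1}$ have $\alpha=u_1$ and level at most $r_1$. So $N_{i1}P_1=P_1$ by (6). By (8), this gives $X_{11}=1$, and $X_{i1}=0$ for $i\rhd1$.

Suppose $1\prec i$. By admissibility, every seed with $\beta>v_1$ is active. So $N_{ij}=M(v_i,v_1)N_{1j}$ for all $j$. In particular, $X_{i1}=\rho_iP_iM(v_i,v_1)P_1$.

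For $j\geq 2$ we have $X_{1j}=(1-z_1)P_1N_{1j}P_j$. By §2.2, $\operatorname{Det}X$ equals $\operatorname{Det}$ of the Schur complement of $X_{11}$. By (8), its entries are
$$X_{ij}-X_{i1}X_{1j}=X'_{ij}+(z_1^{-1}-1)\,\mathbf 1_{1\prec i}\,\rho_i'\,P_iM(v_i,v_1)(1-P_1)N_{1j}P_j .$$
The last operator is trace class, since every idempotent in it equals $\chi_0$ modulo trace class.

Hence $\operatorname{Det}X=f(1/z_1)$ for an entire function $f$ with $f(1)=\operatorname{Det}X'$. For every $k\ge0$,
$$\oint\frac{z^{-k}\,dz}{2\pi\mathrm i\,z(1-z)}=1 .$$
So the $z_1$ integral equals $f(1)$. ∎

### 3.5 Proof of Proposition 7

We use induction on $n$, the case $n=0$ being trivial. For $\tau\le u_1$, define a random $\tau$-front $\omega^\tau$ as follows.

* Replace each seed $(\alpha,\beta,s)$ of $\omega$ having $\alpha\le\tau$ by $(\tau,\beta,s)$.
* For each nucleation $(\alpha,\beta)$ with $\alpha\le\tau$, $\beta\le V$ and $h_\omega(\alpha,\beta)>-\infty$, insert the seed $(\tau,\beta,h_\omega(\alpha,\beta))$.

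Only nucleations in a fixed bounded rectangle occur, and $\omega^\tau=\omega$ for very negative $\tau$.

As $\tau$ increases, the active seeds move at unit speed. A seed becomes active when $\tau$ reaches it, which causes no jump in $X$. At a nucleation $(\tau,w)$ with $w\le V$, the front jumps from $\omega^{\tau-}$ to $\omega^{\tau-}\oplus w$. The compensation formula for the Poisson process and Lemma 9 give
$$\mathbb E\,\Phi(\omega^{u_1})=\Phi(\omega).\tag{16}$$

To justify (16), we check that $\Phi$, $\partial_\tau\Phi$ and the jumps of $\Phi$ are bounded. They vanish once a point is violated. Before that, the levels of the active seeds with $\beta\le V$ lie between the lowest level in $\omega$ and $\max_ir_i$. By (13), a seed can be dropped from $M(v)$ if a later active seed has at least the same level. So each $N_{ij}$ is a product of a bounded number of idempotents with bounded parameters, also after one insertion. The required trace norm bounds follow from (5).

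Splitting chains at the line $u=u_1$ shows that, almost surely, $h_\omega(p_i)=h_{\omega^{u_1}}(p_i)$ for all $i$. The right side uses only nucleations with first coordinate greater than $u_1$. These are independent of $\omega^{u_1}$.

Condition on $\omega^{u_1}$ and consider the event in the proposition.

* If $\omega^{u_1}$ violates $p_1$, its conditional probability is $0$. This equals $\Phi(\omega^{u_1})$ by Lemma 8.
* Otherwise the constraint at $p_1$ holds almost surely. By induction, the conditional probability is $\Phi'(\omega^{u_1})$. This equals $\Phi(\omega^{u_1})$ by Lemma 10.

Taking expectations and using (16) proves the proposition, and with it Theorem 1. ∎

## 4. The Toda equations

### 4.1 Proof of Theorem 2

Let $\Lambda=\{i\}$ in case (a) and $\Lambda=\{1,\dots,n\}$ in case (b). Let $\partial_u$ and $\partial_v$ move together the points with indices in $\Lambda$. In both cases small motions preserve $\prec$ and $\rhd$, so $\rho$ and $\gamma$ stay constant. Apart from the invertibility of $A$, this is all we use about these coefficients.

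Let $T$ act as $S$ on the components in $\Lambda$ and as $0$ on the others. Put $r^\pm=r\pm\sum_{k\in\Lambda}e_k$.

For $k\in\Lambda$ we have $h_0(u_k)<r_k$ and $h_0(-v_k)<r_k$. By Lemma 6, the operators $N_{ij}$ may therefore be treated as constant in computing $\partial_uX$ in trace norm, and in computing
$$\partial_u(W\chi_r)=(WT-TW)\chi_r,\qquad\partial_v(\chi_rW)=\chi_r(T^*W-WT^*).\tag{17}$$
The same holds with $r^+$ in place of $r$.

Let $E_r:\mathbb C^\Lambda\to\ell^2(\mathbb Z)^n$ send $e_k$ to the vector $|r_k\rangle$ in component $k$. Define
$$\Psi_r=E_r-R_rWE_r,\qquad B_r=E_{r^+}^*\Psi_r,\qquad\Sigma_r=E_r^*W\Psi_r,\qquad q_r=E_{r^+}^*R_rE_{r^+}.$$
In case (b), $q_r=Q_r$. The map $\Psi_r$ is characterized by two conditions: $\Psi_r-E_r$ takes values in $\operatorname{Ran}\chi_r$, and $\chi_rW\Psi_r=0$.

We have $\mathbf U^{-1}X\mathbf U=1-\chi_r+\chi_rW\chi_r$. Replacing $r$ by $r^\pm$ changes this operator by finite rank. By §2.2 and the Schur and Jacobi determinant formulas,
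$$\det\Sigma_r=D_{r^-}/D_r,\qquad\det q_r=D_{r^+}/D_r.\tag{18}$$
If also $D_{r^\pm}\ne0$, block inversion gives
$$\Sigma_r=q_{r^-}^{-1},\qquad\Sigma_{r^+}=q_r^{-1},\qquad R_rE_{r^+}=\Psi_{r^+}q_r.\tag{19}$$

Differentiate $\chi_rW\Psi_r=0$ in $v$, using (17) and $\chi_rT^*=T^*\chi_r+E_{r^+}E_r^*$. This gives
$$\chi_rW(\partial_v\Psi_r-T^*\Psi_r)=-E_{r^+}\Sigma_r .$$
Both $\partial_v\Psi_r$ and $T^*\Psi_r$ take values in $\operatorname{Ran}\chi_r$. Hence $\partial_v\Psi_r=T^*\Psi_r-R_rE_{r^+}\Sigma_r$. Applying $E_{r^+}^*$ yields
$$\partial_vB_r=I-q_r\Sigma_r.\tag{20}$$

**(a)** By (5),
$$\mathbf U^{-1}(\partial_uX)\mathbf U=-E_rE_{r^+}^*+E_rE_{r^+}^*W\chi_r+\chi_rWE_rE_{r^+}^* .$$
Multiply by $\mathbf U^{-1}X^{-1}\mathbf U=1-\chi_r+R_r$ and take the trace. Since $\chi_rE_r=0$ and $E_{r^+}^*E_r=0$, only the last term contributes. Thus
$$\partial_u\log D_r=E_{r^+}^*R_rWE_r=-B_r .$$
Here $B_r$, $q_r$ and $\Sigma_r$ are scalars. So (20) and (18) give the claim.

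**(b)** Put $\Omega=R_rE_{r^+}$. By (17),
$$\partial_uq_r=-E_{r^+}^*R_r(WT-TW)\Omega .$$
We have $\chi_rTW\Omega=T\chi_{r^+}W\Omega=0$. Also $T\Omega=\chi_rT\Omega+E_rq_r$, so $R_rWT\Omega=T\Omega-\Psi_rq_r$. By (19), $E_{r^+}^*T\Omega=B_{r^+}q_r$. Therefore
$$\partial_uq_r=(B_r-B_{r^+})q_r .$$
Apply (20) at $r$ and at $r^+$, and use (19):
$$\partial_v(\partial_uq_r\,q_r^{-1})=q_{r^+}q_r^{-1}-q_rq_{r^-}^{-1}.$$
Together with (18), this proves (b). ∎

### 4.2 Proof of Corollary 3

All indices are maximal, so (2) reads $F_r=D_r(0)$. Since $F_r>0$ on the allowed set, the equations follow from Theorem 2.

It remains to compare with [MQR]. Order the points from left to right, so that
$$G_{ij}=N_{ij}-\mathbf 1_{i>j}.\tag{21}$$
Then $\mathbf U^{-1}X\mathbf U=1+K^0-K^1$, where
$$K^0_{ij}=\mathbf 1_{i<j}\,\chi_{r_i}U(p_i)^{-1}U(p_j)\chi_{r_j},\qquad K^1_{ij}=\chi_{r_i}U(p_i)^{-1}J_{-v_i,u_j}U(p_j)\chi_{r_j}.$$
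The operator $\mathbf U(1+K^0)\mathbf U^{-1}$ is block unitriangular and has the same matrix $A$ as $X$. By §2.2,
$$D_r(0)=\det\big(1-(1+K^0)^{-1}K^1\big).\tag{22}$$

We have $U(p)=e^{2x}e^{2t\nabla+x\Delta}$, with $\nabla=(S-S^{-1})/2$. So at equal times, $K^1-K^0$ is the kernel $\chi_rK^{\rm ext}\chi_r$ of [MQR], conjugated by $\operatorname{diag}(e^{-2x_i})$.

Their determinant is taken after a diagonal conjugation that makes both $K^0$ and $K^1$ trace class [MQR, Appendix B]. After that conjugation, factor out the unitriangular operator $1+K^0$. The result is (22), because a diagonal conjugation does not change principal minors. Their matrix $Q_r$ likewise agrees with ours up to a diagonal conjugation, which is constant under simultaneous translation of the points. ∎

## 5. Proof of Theorem 4

### 5.1 Existence

Properties 1 and 2 follow from §1.1. To prove (4), first delete the fixed points with $t\le0$, and suppose that $h_0$ has finite support.

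The identity $F_r=\operatorname{Det}X$, with $G$ given by (21), extends to all $\mathbf p\in\mathcal S_n$ with positive times. Indeed, the points $p_j+(j\varepsilon,(n-j)\varepsilon)$ are pairwise space-like. For small $\varepsilon>0$ they have the same $N_{ij}$, by (11). Both sides of the identity converge as $\varepsilon\downarrow0$.

Next, $F_r$ is continuous in $p_i\in\mathcal R$. On the allowed set, $h(p_i)>r_i$ holds exactly when some nucleation in the backward cone of $p_i$ has height greater than $r_i$. So moving $p_i$ changes $F_r$ by at most the area of the symmetric difference of the two cones.

Cut $\mathcal R$ along the lines $u_i=y$ and $v_i=-y$, for $y$ in the support of $h_0$. On each open cell there are two possibilities.

* The interval $[-v_i,u_i]$ contains no point of the support. Then $F$ does not depend on $(p_i,r_i)$, and (3) is trivial.
* It contains a point of the support. Then $t_i>0$, and all the operators $N_{jk}$ are constant on the cell. So $F$ is smooth there, and the computation in §4.1 gives (3).

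The right side of (3) is bounded. Integrate over each cell and use continuity to reach its boundary. Summing over the cells gives (4).

For general $h_0$, use the approximations of Lemma 5. A pair allowed for $h_0$ is allowed for each $h_0^{(k)}$, and the lower bound of §1.1 is uniform in $k$. So (4) passes to the limit by bounded convergence.

### 5.2 Uniqueness

Let $\tilde F$ be another family with properties 1–3. Assume inductively that $\tilde F=F$ for fewer than $n$ points. On the allowed set put $\delta=\log F-\log\tilde F$. By property 2, $\delta=0$ if two points coincide or if some point has $t\le0$.

Fix $L$ and restrict all coordinates to $[-L,L]$. Put $u_0=v_{n+1}=-L$ and
$$|\mathbf p|=\sum_j(u_j+v_j+2L).$$
Let $\mathcal C_0$ be the set of all such configurations in $\mathcal S_n$. For $1\le i\le n$, let $\mathcal C_i\subset\mathcal C_0$ be the subset on which $v_i=v_{i+1}$. Define
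$$m_i(\theta)=\sup\{|\delta(\mathbf p,r)|:\ \mathbf p\in\mathcal C_i,\ |\mathbf p|\le\theta,\ (\mathbf p,r)\text{ allowed}\}.$$
These functions are nondecreasing, and they are bounded by property 1. Moreover $m_n=0$, because $v_n=-L$ forces $t_n\le0$.

Let $\mathbf p\in\mathcal C_{i-1}$, with $(\mathbf p,r)$ allowed. Apply (4) to both families, moving the $i$-th point in the rectangle
$$[u_{i-1},u_i]\times[v_{i+1},v_i].$$
Throughout this rectangle the configuration stays in $\mathcal S_n$. It also stays allowed, because $\underline h$ is monotone.

At the corner $(u_{i-1},v_i)$ we have $\delta=0$. For $i=1$ that point has $t\le0$, and for $i\ge2$ it coincides with $p_{i-1}$. The two corners with second coordinate $v_{i+1}$ give configurations in $\mathcal C_i$.

If $r-e_i$ is not allowed, the two integrands both equal $-1$. Otherwise, by property 1, they differ by at most a constant times $m_0(|\mathbf p'|)$, where $\mathbf p'$ is the configuration at the point of integration. Hence, for a constant $C$,
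$$m_{i-1}(\theta)\le2m_i(\theta)+C\int_0^\theta m_0(\theta')\,d\theta',\qquad i=1,\dots,n.$$
Iterating gives $m_0(\theta)\le2^nC\int_0^\theta m_0$. By Gronwall's inequality, $m_0=0$. Since $L$ is arbitrary, $\tilde F=F$ for $n$ points. ∎
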